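\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\alph{enumi}}

\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\id}{id}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Zhat}{\widehat{\Z}}
\newcommand{\HFp}{H\mathbf{F}_{p}}
\newcommand{\bousclass}[1]{\langle #1 \rangle}

\begin{document}

\title{Strange spectra and self-equivalences in stable homotopy theory}
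\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Using the fact that the Brown-Comenetz dual of the sphere has no mod
$p$ homology, we show that every exact self-equivalence of the homotopy
category of finite spectra is isomorphic to a suspension, and that the
graded center of this category is $\pi_{*}S$.  The method applies to
any stable $\infty$-category whose homotopy category satisfies a simple
condition.  In particular, it shows that the homotopy theories of
$MU$-modules and of $BP$-modules are determined by their homotopy
categories.
\end{abstract}

\maketitle

\section{Introduction}

In~\cite{margolis-book}, Margolis asked to what extent the stable
homotopy category is determined by its formal properties.  The best
known result in this direction is the rigidity theorem of
Schwede~\cite{schwede}, which builds on~\cite{schwede-shipley}: a
stable homotopy theory whose homotopy category is equivalent, as a
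triangulated category, to that of spectra is itself equivalent to
spectra.  Given an exact equivalence $\Phi$, Schwede forms the functor
$X\mapsto X\wedge \Phi S$, which exists at the level of models, and
shows by computing with Toda brackets that it is an equivalence.

This argument does not identify the new functor with $\Phi$.  So it
leaves open whether the stable homotopy category has \emph{exotic
self-equivalences}, that is, exact self-equivalences other than the
suspensions.  As far as we know, this has remained open even for finite
spectra.  In the language of Lunts and Orlov~\cite{lunts-orlov}, the
model is unique, and the problem is whether it is \emph{strongly}
unique.  For a smooth projective variety the analogous statement is a
theorem of Orlov~\cite{orlov}, whose proof depends on an ample sequence
of line bundles.  There is no such sequence of finite spectra.

We solve this problem for finite spectra.  Write $\cF$ for the stable
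$\infty$-category of finite spectra, and $h\cC$ for the homotopy
category of $\cC$.

\begin{theorem}\label{thm-sphere}\
\begin{enumerate}
\item If $\cD$ is a stable $\infty$-category, then every fully faithful
exact functor $\Phi \colon h\cF \to h\cD$ is isomorphic, as an exact
functor, to $X\mapsto X\wedge \Phi S$.
\item Every exact self-equivalence of $h\cF$ is isomorphic to
$\Sigma^{n}$ for some $n$.
\item Every natural transformation $\Sigma^{n}\to \id$ of functors on
$h\cF$ is multiplication by a unique element of $\pi_{n}S$.
\end{enumerate}
\end{theorem}

Our proof does not use Schwede's theorem, and it involves no Toda
brackets.  The idea comes instead from the study of the Bousfield
lattice by Hovey and Palmieri~\cite{hovey-palmieri}.  Following
Ravenel~\cite{ravenel}, they use Brown-Comenetz duality to pass between
the vanishing of maps and the vanishing of smash products.  They call a
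spectrum \emph{strange} if its Bousfield class lies strictly below
$\bousclass{\HFp}$, and they show that the Brown-Comenetz duals of $S$,
$X(n)$, and $BP$ are strange.  For the sphere this goes back to
Margolis~\cite{margolis-em} and Lin~\cite{lin}.  In
\cite{hovey-palmieri} strange spectra are a source of counterexamples.
We show that they are also a source of rigidity.

\begin{theorem}\label{thm-rings}
Let $\cC$ be either
\begin{enumerate}
\item a thick subcategory of the $p$-torsion perfect modules over a
connective ring spectrum $R$ of finite type whose Brown-Comenetz dual is
strange, or
\item the $\infty$-category of all perfect modules over $MU$ or $BP$.
\end{enumerate}
Then for any stable $\infty$-category $\cD$, every equivalence of
categories $h\cC \to h\cD$ is induced by an equivalence $\cC \to \cD$,
which is unique up to isomorphism.
\end{theorem}

Note that the given equivalence need not be exact, or even commute with
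suspension.  Rigidity has been proved in a few cases besides the sphere,
for instance for $K$-local spectra at the prime $2$ by
Roitzheim~\cite{roitzheim}, but we know of no earlier result of this kind
for $MU$ or $BP$.  Some hypothesis is certainly needed.  Following
Franke, Patchkoria and
Pstr\k{a}gowski~\cite{patchkoria-pstragowski} show that the homotopy
category of $BP\langle n\rangle$-modules has an exotic algebraic model
when $p$ is large compared to $n$.

The mechanism is as follows.  Strangeness lets us attach cells of very
high dimension to an object $P$ so that no nonzero map from $P$ to a
given target extends over them.  By doing this repeatedly, we
approximate any coherent diagram by one which can be recovered from the
homotopy category alone.  Hence any equivalence of homotopy categories
transports coherent diagrams, and a large enough diagram encodes all of
$\cC$.  The recovery step is a form of the realization theorem for
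centric diagrams of Dwyer and Kan~\cite{dwyer-kan}.  The use of extra
cells to eliminate unwanted maps is in the spirit of Corner's
realization theorems in algebra~\cite{corner}.

We do not completely settle the problem for infinite spectra.  There we
prove that an exact self-equivalence agrees with a suspension on
objects, and on morphisms modulo phantom maps.

The paper is organized as follows.  In Section~\ref{sec-deep} we isolate
the property of $h\cC$ that we need, and we verify it in the examples.
We construct the approximating diagrams in Section~\ref{sec-marked}, and
use them to prove Theorem~\ref{thm-rings} in Section~\ref{sec-lifting}.
That theorem covers torsion finite spectra; in Section~\ref{sec-finite}
we remove the torsion hypothesis and prove Theorem~\ref{thm-sphere}.
Section~\ref{sec-infinite} is about infinite spectra, and ends with two
questions.

We use the language of stable $\infty$-categories~\cite{lurie-ha}.  We
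write $[X,Y]$ for maps in the homotopy category and $\map(X,Y)$ for the
mapping spectrum.  Ring spectra are $E_{1}$-rings, and \emph{finite type}
means that each homotopy group is finitely generated over $\Z$, or each
is finitely generated over $\Z_{(p)}$.  An object is \emph{torsion} if
its identity map has finite order, and \emph{$p$-torsion} if that order
is a power of $p$.  An exact functor of triangulated categories includes
a natural isomorphism $\phi \colon \Phi \Sigma \to \Sigma \Phi$.

\section{Deep categories and strange spectra}\label{sec-deep}

We begin with the condition that drives all of our arguments.

\begin{definition}\label{defn-deep}
A stable $\infty$-category $\cC$ is \emph{deep} if $h\cC$ is equivalent
to a category with countably many morphisms, and if for all objects $P$,
$T$, and $W$ there is a map $i\colon P\to P'$ such that
\begin{enumerate}
\item $i_{*}\colon [W,P]\to [W,P']$ is bijective, and
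\item $i^{*}\colon [P',T]\to [P,T]$ is zero.
\end{enumerate}
\end{definition}

This condition depends only on the category $h\cC$, and not on its
triangulation.  We usually apply it in the following form.  Given finitely
many objects $W_{l}$, we can choose $i$ so that (b) holds and the cofiber
$Z$ of $i$ satisfies $[W_{l},Z]=0$ for all $l$.  To see this, take
$W=\bigoplus (W_{l}\oplus \Sigma^{-1}W_{l})$.

Now fix a prime $p$.  Let $I$ be the spectrum representing $X\mapsto
\Hom(\pi_{0}X,\Q/\Z_{(p)})$, and let $IX=\map(X,I)$ be the Brown-Comenetz
dual of $X$.  If $R$ is connective and of finite type, then
$\bousclass{IR}\leq \bousclass{\HFp}$, and $IR$ is strange if and only if
$\HFp \wedge IR=0$; see \cite[Sections 3 and 8]{hovey-palmieri}.  Since
$I^{2}R$ is the $p$-completion of $R$, we have $\map(\HFp,R)\simeq I(\HFp
\wedge IR)$.  So it is equivalent to ask that $\map(\HFp,R)=0$.

\begin{proposition}\label{prop-strange}
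Suppose $R$ is a connective ring spectrum of finite type and $IR$ is
strange.  Then every thick subcategory of the $p$-torsion perfect
$R$-modules is deep.
\end{proposition}

\begin{proof}
Countability is clear.  Given $P$, $T$, and $W$, put $M=\map_{R}(P,T)$.
This spectrum lies in the thick subcategory generated by $R$, and its
homotopy groups are finite $p$-groups.  Hence $\HFp \wedge IM=0$.  The
homotopy groups of $IM$ are also $p$-groups, so $H\Z \wedge IM=0$.
The Postnikov section $A=\tau_{\leq m}S$ is a finite extension of
$H\Z$-modules, so $A\wedge IM=0$ too.  Since $M\simeq I^{2}M$, we find that
\[
\map(A,M)\simeq I(A\wedge IM)=0.
\]

We can build $A$ from $S$ by attaching cells of dimension at least $m+2$,
finitely many in each dimension.  Let $K_{j}$ be the $j$-skeleton.  The
Milnor sequence shows that $\lim_{j}[K_{j},M]=0$.  These groups are
finite, so for some $j$ the restriction $[K_{j},M]\to [S,M]$ is zero.  Let
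$i$ be the map $P\to K_{j}\wedge P$.  Then condition~(b) of
Definition~\ref{defn-deep} holds.  The spectrum $\map_{R}(W,P)$ is bounded
below and $K_{j}/S$ is $(m+2)$-connective, so (a) holds provided we chose
$m$ large enough.
\end{proof}

\begin{example}\label{eg-strange}
The duals of $S$, $X(n)$, and $BP$ are strange by \cite[Lemma 7.1 and
Theorem 8.4]{hovey-palmieri}.  Thus, for $n\geq 1$, the finite $p$-local
spectra of type at least $n$ form a deep category.  More generally,
$\map(\HFp,R)=0$ whenever $R_{(p)}$ is harmonic.  Suspension spectra are
harmonic~\cite{hopkins-ravenel}, so the proposition also applies to
$R=\Sigma^{\infty}_{+}\Omega B$ for any simply connected space $B$ of
finite type.
\end{example}

\begin{example}\label{eg-torsion}
Let $\cF_{t}\subseteq \cF$ consist of the torsion finite spectra.  Each
object is a finite wedge of $p$-torsion objects, and there are no maps
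between different primes, so $\cF_{t}$ is deep.  On the other hand, $\cF$
is not deep.  If $S\to P'$ is injective on $\pi_{0}$, then some map $P'\to
S$ has nonzero degree on $S$.
\end{example}

For $MU$ and $BP$ we do not need the torsion hypothesis.  Recall that $BP$
is an $E_{2}$-ring, and indeed an $E_{4}$-ring~\cite{basterra-mandell}.

\begin{proposition}\label{prop-MU}
Suppose $R$ is an $E_{2}$-ring of finite type, and $\pi_{*}R$ is a
polynomial ring over $\Z$ or $\Z_{(p)}$ on infinitely many generators
$x_{1},x_{2},\dots$ of positive even degree.  Then the $\infty$-category of
perfect $R$-modules is deep.
\end{proposition}

\begin{proof}
Because $R$ is an $E_{2}$-ring, $\pi_{*}R$ acts naturally on all
$R$-modules.  The ring $\pi_{*}R$ is coherent, so $[P,T]_{*}$ is a finitely
presented $\pi_{*}R$-module when $P$ and $T$ are perfect.  A finite
presentation involves only finitely many generators, so $x_{N}$ acts
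injectively on $[P,T]_{*}$ for all large $N$.  Let $i\colon P\to P/x_{N}$ be
the cofiber of $x_{N}$.  The image of $i^{*}$ is the kernel of $x_{N}$, which
is zero.  The degrees of the $x_{N}$ tend to infinity and $[W,P]_{*}$ is
bounded below, so $i_{*}$ is bijective on $[W,P]$ for large $N$.
\end{proof}

\section{Marked diagrams}\label{sec-marked}

In this section we encode a deep category as a single diagram, and then
modify that diagram by attaching cells.  We start with the encoding.

A functor $f\colon U\to \cC$ is a \emph{localization} at a set of arrows of
$U$ if, for every $\infty$-category $\mathcal{E}$, composition with $f$
identifies the functors $\cC \to \mathcal{E}$ with the full subcategory of
functors $U\to \mathcal{E}$ which invert those arrows.

\begin{lemma}\label{lem-poset}
If $\cC$ is deep, then there is a localization $f\colon U\to \cC$ with $U$ a
countable partially ordered set.
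\end{lemma}

\begin{proof}
Every small $\infty$-category is the localization of a partially ordered set
$U'$ at a set $w$ of arrows; see~\cite{barwick-kan} or
\cite[Section 6.3.7]{kerodon}.  For $U\subseteq U'$, let $L(U)$ be the
localization of $U$ at the arrows of $w$ that it contains.  The functor $L$
preserves filtered unions.  If $U$ is countable, then $L(U)$ has countably many
isomorphism classes of objects, and its mapping spaces have countable homotopy
sets and groups.  The same is true of $\cC=L(U')$.

We can therefore choose countable subsets $U_{0}\subseteq U_{1}\subseteq
\cdots$ with the following properties.  The functor $L(U_{0})\to \cC$ is
essentially surjective.  For objects of $L(U_{j})$, every element of a homotopy
set or group of their mapping space in $\cC$ lifts to $L(U_{j+1})$.  Finally,
two such elements of $L(U_{j})$ which agree in $\cC$ already agree in
$L(U_{j+1})$.  Then $U=\bigcup U_{j}$ has $L(U)\simeq \cC$.
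\end{proof}

Given a partially ordered set $U$, let $V=U\times \mathbf{N}^{\mathrm{op}}$, so
that
\[
(a,m)\leq (b,n) \quad \text{if and only if} \quad a\leq b \text{ and } m\geq n.
\]
Let $V^{+}$ be $V$ with a largest element $\infty$ adjoined.  The extra
coordinate $m$ will measure the quality of an approximation.  Recall that a map
of towers of abelian groups is a \emph{pro-isomorphism} if its kernel and
cokernel are pro-zero, and that it then induces isomorphisms on $\lim$ and
$\lim^{1}$.

\begin{proposition}\label{prop-marking}
Suppose $\cC$ is deep, $U$ is a countable partially ordered set, and $f\colon
U\to \cC$ is a functor.  Let $\cG$ be a countable set of self-equivalences of the
category $h\cC$.  Then there is a sequence $X_{0}\to X_{1}\to \cdots$ of functors
$V^{+}\to \cC$, with colimit $X\colon V^{+}\to \Ind \cC$, having the following
properties.
\begin{enumerate}
\item The restriction of $X_{0}$ to $V$ is $(a,m)\mapsto f(a)$, and
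$X_{0}(\infty)=0$.
\item For each $W\in \cC$ there is an $m_{0}$ such that $[W,f(a)]\to [W,X(a,m)]$
is bijective for all $a\in U$ and all $m\geq m_{0}$.
\item For all $\Psi \in \cG$ and all $u\leq v$ in $V$, the map of towers
\[
\{[\Psi X_{j}(u),X(v)]\}_{j}\longrightarrow \{[\Psi X_{j}(u),X(\infty)]\}_{j}
\]
is a pro-isomorphism.
\end{enumerate}
\end{proposition}

\begin{proof}
Part~(a) defines $X_{0}$.  List the objects of $\cC$, up to isomorphism, as
$W_{1},W_{2},\dots$.  There are countably many quadruples $(u,v,\Psi,\epsilon)$
with $u\leq v$ in $V$, $\Psi \in \cG$, and $\epsilon \in \{0,-1\}$.  Choose a
sequence $(u_{j},v_{j},\Psi_{j},\epsilon_{j})$, $j\geq 0$, in which each of them
occurs infinitely often.

Suppose we have constructed $X_{j}$.  For $v\in V$, let $C_{j}(v)$ be the cofiber
of $X_{j}(v)\to X_{j}(\infty)$.  Since $\cC$ is deep, there is a map $i\colon
X_{j}(u_{j})\to P'$, with cofiber $Z_{j}$, such that
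\begin{itemize}
\item[(1)] every map $P'\to \Psi_{j}^{-1}\Sigma^{\epsilon_{j}}C_{j}(v_{j})$
vanishes on $X_{j}(u_{j})$;
\item[(2)] $[W_{l},Z_{j}]=0$ for all $l\leq m$, where $m$ is the second
coordinate of $u_{j}$;
\item[(3)] $[\Psi_{k}X_{k+1}(u_{k}),\Sigma^{\epsilon_{k}}Z_{j}]=0$ for all $k<j$.
\end{itemize}
For $u\in V$ and $A\in \cC$, let $u_{!}A$ be the free diagram on $A$ at $u$.  Its
value at $w$ is $A$ if $w\geq u$, and is zero otherwise.  Define $X_{j+1}$ to be
the pushout of
\[
X_{j}\longleftarrow (u_{j})_{!}X_{j}(u_{j})\xrightarrow{\ i\ }(u_{j})_{!}P'.
\]
The map $X_{j}(u_{j})\to X_{j+1}(u_{j})$ is $i$, and the cofiber of $X_{j}\to
X_{j+1}$ is $(u_{j})_{!}Z_{j}$.  It follows that $C_{j}(v)\to C_{j+1}(v)$ is an
equivalence if $v\geq u_{j}$, and has cofiber $Z_{j}$ otherwise.

To prove (b), choose $m_{0}$ so that $W$ and $\Sigma W$ occur among
$W_{1},\dots,W_{m_{0}}$, and let $m\geq m_{0}$.  The map $X_{j}(a,m)\to
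X_{j+1}(a,m)$ is an equivalence unless $u_{j}\leq (a,m)$.  In that case the second
coordinate of $u_{j}$ is at least $m_{0}$, so (2) shows that the map is bijective
on $[W,-]$.  Now pass to the colimit.

For (c), let $C(v)$ be the cofiber of $X(v)\to X(\infty)$, which is the colimit of
the $C_{j}(v)$.  It is enough to show that the tower $\{[\Psi
X_{j}(u),\Sigma^{\epsilon}C(v)]\}_{j}$ is pro-zero for $\epsilon=0$ and
$\epsilon=-1$.  Let $k$ be any of the infinitely many indices with
$(u_{k},v_{k},\Psi_{k},\epsilon_{k})=(u,v,\Psi,\epsilon)$.  By compactness, a map
$\Psi X_{k+1}(u)\to \Sigma^{\epsilon}C(v)$ factors through
$\Sigma^{\epsilon}C_{j}(v)$ for some $j>k$.  By (3), it lifts step by step to
$\Sigma^{\epsilon}C_{k+1}(v)$.  But $C_{k+1}(v)\simeq C_{k}(v)$, because $v\geq
u_{k}$.  So by (1), our map vanishes on $\Psi X_{k}(u)$.  Thus the map from stage
$k+1$ to stage $k$ of the tower is zero, for infinitely many $k$.
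\end{proof}

We think of the cells $Z_{j}$ as marks placed on the vertex $u_{j}$.  A mark on $u$
appears in both $X(v)$ and $X(\infty)$ when $v\geq u$, and so cancels in the cofiber.
This is why it can be chosen to obstruct all maps to that cofiber.

Note that (b), applied to $W$ and $\Sigma W$, shows that the natural map
\begin{equation}\label{eq-limit}
f(a)\longrightarrow \lim_{m}X(a,m)
\end{equation}
is an equivalence in $\Ind \cC$.

\section{Lifting functors and natural transformations}\label{sec-lifting}

We now transport marked diagrams along an equivalence of homotopy categories.
Throughout this section, $\cC$ is deep, $\cD$ is a stable $\infty$-category, and
$f\colon U\to \cC$ is a localization as in Lemma~\ref{lem-poset}.

\begin{proposition}\label{prop-lift}
If $\Phi \colon h\cC \to h\cD$ is an equivalence of categories, then there is a
functor $F\colon \cC \to \cD$ with $hF\cong \Phi$.
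\end{proposition}

\begin{proof}
Apply Proposition~\ref{prop-marking}, taking for $\cG$ the functors
$\Psi_{k}=\Phi^{-1}\Sigma^{k}\Phi$ with $k\in \Z$.  For each $w\in V^{+}$
separately, choose maps in $\cD$ representing the sequence $\Phi X_{0}(w)\to \Phi
X_{1}(w)\to \cdots$.  Let $Y(w)$ be its colimit in $\Ind \cD$, with structure maps
$y_{j}\colon \Phi X_{j}(w)\to Y(w)$.  For $W\in \cC$ we then have bijections
\begin{equation}\label{eq-transport}
[\Phi W,Y(w)]\cong [W,X(w)],
\end{equation}
natural in $W$.  For each $u\in V$, the Milnor sequence gives a map $q_{u}\colon
Y(u)\to Y(\infty)$ such that
\[
q_{u}\circ y_{j}=y_{j}\circ \Phi \bigl(X_{j}(u)\to X_{j}(\infty)\bigr)
\]
for all $j$.  Under \eqref{eq-transport}, $q_{u}$ corresponds to the map $X(u)\to
X(\infty)$.

So far $Y$ is only a family of objects.  To make it a functor, suppose $u\leq v$.  We
have
\[
\pi_{k}\map(\Phi X_{j}(u),Y(w))\cong [\Psi_{k}X_{j}(u),X(w)].
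\]
By Proposition~\ref{prop-marking}(c), $q_{v}$ induces a pro-isomorphism between these
towers for $w=v$ and $w=\infty$.  The Milnor sequence now shows that
\[
(q_{v})_{*}\colon \map(Y(u),Y(v))\longrightarrow \map(Y(u),Y(\infty))
\]
is an equivalence.  Therefore the space of maps from $q_{u}$ to $q_{v}$ in the slice
category $(\Ind \cD)_{/Y(\infty)}$ is contractible.  Consider the full subcategory of
$V\times (\Ind \cD)_{/Y(\infty)}$ on the pairs $(u,q_{u})$.  Its mapping spaces are
contractible when $u\leq v$ and empty otherwise, so its projection to $V$ is an
equivalence.  The other projection makes $Y$ into a functor $V\to \Ind \cD$, with
$q_{v}\circ Y(u\leq v)=q_{u}$.

We claim that
\begin{equation}\label{eq-compatible}
Y(u\leq v)\circ y_{j}=y_{j}\circ \Phi X_{j}(u\leq v)
\end{equation}
in the homotopy category.  As $j$ varies, each side defines an element of
$\lim_{j}[\Phi X_{j}(u),Y(v)]$.  The two elements have the same image in
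$\lim_{j}[\Phi X_{j}(u),Y(\infty)]$.  A pro-isomorphism is injective on limits, so they
are equal.

Now define $f'\colon U\to \Ind \cD$ by $f'(a)=\lim_{m}Y(a,m)$.  Let $D$ be any object of
$\cD$.  By Proposition~\ref{prop-marking}(b), \eqref{eq-transport}, and
\eqref{eq-compatible}, the maps $y_{0}$ identify the tower $\{[D,Y(a,m)]\}_{m}$, for
large $m$, with the constant tower $[D,\Phi f(a)]$.  The same holds for $\Sigma D$, so
there is no $\lim^{1}$ term, and
\[
[D,f'(a)]\cong [D,\Phi f(a)].
\]
This bijection is natural in $D$, and it is natural in $a$ by \eqref{eq-compatible}.  By
the Yoneda lemma it is induced by maps $\Phi f(a)\to f'(a)$, natural in $a$ up to
homotopy.  These maps are equivalences, because $\cD$ generates $\Ind \cD$.

Thus we may regard $f'$ as a functor to $\cD$, and $hf'\cong \Phi \circ hf$.  In
particular, $f'$ inverts every arrow that $f$ does.  Since $f$ is a localization,
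$f'\simeq F\circ f$ for some $F\colon \cC \to \cD$.  The same universal property, with
target $h\cD$, turns the isomorphism $hF\circ hf\cong \Phi \circ hf$ into an isomorphism
$hF\cong \Phi$.
\end{proof}

Nothing in this construction suggests that $F$ is exact.  Fortunately, exactness is
automatic.

\begin{lemma}\label{lem-exact}
Let $(\Phi,\phi)\colon h\cC \to h\cD$ be an exact equivalence, and let $F\colon \cC \to
\cD$ be any functor with a natural isomorphism $hF\cong \Phi$.  Then $F$ is an
equivalence, and the given isomorphism is an isomorphism of exact functors.
\end{lemma}

\begin{proof}
Identify $hF$ with $\Phi$.  Since $F$ preserves zero objects, there is a canonical
natural map $\sigma_{A}\colon \Sigma FA\to F\Sigma A$.  We will show that
$\sigma=\phi^{-1}$.  Then $F$ preserves suspensions, so it is exact by \cite[Corollary
1.4.2.14]{lurie-ha}.  An exact functor which induces an equivalence of homotopy
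categories is an equivalence, so this proves the lemma.

Consider a cofiber sequence
\[
A\xrightarrow{\ s\ }B\xrightarrow{\ t\ }C\xrightarrow{\ r\ }\Sigma A
\]
in $\cC$, and form a cofiber sequence
\[
FA\xrightarrow{Fs}FB\xrightarrow{\ e\ }E\xrightarrow{\ \partial\ }\Sigma FA
\]
in $\cD$.  Applying $F$ to the diagram of pushout squares that defines the first
sequence, we obtain $\kappa \colon E\to FC$ with
\[
\kappa e=Ft \qquad \text{and} \qquad Fr\circ \kappa=\sigma_{A}\partial.
\]
Since $\Phi$ is exact, there is also an isomorphism $\psi \colon E\to FC$ with
\[
\psi e=Ft \qquad \text{and} \qquad \phi_{A}\circ Fr\circ \psi=\partial.
\]
Then $\kappa-\psi=\gamma \partial$ for some $\gamma \colon \Sigma FA\to FC$.  Because
$\Phi$ is full, $\gamma \phi_{A}=F\gamma'$ for some $\gamma'\colon \Sigma A\to C$.  Hence
$\kappa-\psi=F(\gamma'r)\circ \psi$.

Now let $P$ be any object, and choose $i\colon P\to P'$ as in Definition~\ref{defn-deep},
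with $T=W=P$.  Apply the above to the rotated cofiber sequence of $i$ in which $A=P'$,
$C=\Sigma P$, and $r=-\Sigma i$.  Then $\gamma'r=0$ by the choice of $i$, so
$\kappa=\psi$.  Therefore
\[
\sigma_{P'}\phi_{P'}\circ Fr\circ \psi=\sigma_{P'}\partial=Fr\circ \psi.
\]
Cancelling $\psi$ and using the naturality of $\sigma \phi$, we get $F\Sigma i\circ
(\sigma_{P}\phi_{P}-1)=0$.  Since $\Phi$ is fully faithful and $i_{*}$ is injective on
$[P,P]$, it follows that $\sigma_{P}\phi_{P}=1$.
\end{proof}

Natural transformations lift in much the same way as functors do.

\begin{proposition}\label{prop-natural}
If $F,G\colon \cC \to \cD$ are equivalences, then every natural transformation $g\colon
hF\to hG$ is induced by a natural transformation $F\to G$.
\end{proposition}

\begin{proof}
We may assume that $\cD=\cC$ and $F=\id$.  Extend $G$ to $\Ind \cC$, and apply
Proposition~\ref{prop-marking} with $\cG=\{G^{-1}\Sigma^{k}\}_{k\in \Z}$.  As in the proof
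of Proposition~\ref{prop-lift}, the map
\[
\map(X(u),GX(v))\longrightarrow \map(X(u),GX(\infty))
\]
is an equivalence whenever $u\leq v$ in $V$.  The space of natural transformations between
two functors on $V$ is a limit of mapping spaces, indexed by the pairs $u\leq v$.  Hence
natural transformations $X|_{V}\to GX|_{V}$ are the same as natural transformations from
$X|_{V}$ to the constant functor $GX(\infty)$.

The Milnor sequence gives a map $g_{\infty}\colon X(\infty)\to GX(\infty)$ which agrees with
$g$ on each $X_{j}(\infty)$.  The composite $X|_{V}\to X(\infty)\to GX(\infty)$ then lifts
to a natural transformation $\gamma \colon X|_{V}\to GX|_{V}$.  The restriction of
$\gamma_{u}$ to $X_{j}(u)$ is homotopic to
\[
X_{j}(u)\xrightarrow{\ g\ }GX_{j}(u)\longrightarrow GX(u).
\]
Indeed, both define elements of $\lim_{j}[X_{j}(u),GX(u)]$, and these have the same image in
$\lim_{j}[X_{j}(u),GX(\infty)]$ by the naturality of $g$.

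Taking the limit over $m$ and using \eqref{eq-limit}, we obtain a natural transformation
$f\to Gf$.  Its component at $a$ agrees with $g_{f(a)}$ after composition with $Gf(a)\to
GX(a,m)$, for every $m$.  By Proposition~\ref{prop-marking}(b), it is therefore homotopic to
$g_{f(a)}$.  Since $f$ is a localization, this natural transformation comes from one of the
form $\id \to G$.  As $f$ is essentially surjective, the latter induces $g$.
\end{proof}

Putting these results together, we get the following theorem.

\begin{theorem}\label{thm-deep}
Suppose $\cC$ is deep and $\cD$ is a stable $\infty$-category.  Then every equivalence of
categories $\Phi \colon h\cC \to h\cD$ is isomorphic to $hF$ for an equivalence $F\colon \cC
\to \cD$, which is unique up to isomorphism.  If $\Phi$ is exact, then $\Phi \cong hF$ as
exact functors.
\end{theorem}

\begin{proof}
The category $\cD$ is deep as well.  By Proposition~\ref{prop-lift}, $\Phi$ and $\Phi^{-1}$
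lift to functors $F$ and $F'$.  The composites $F'F$ and $FF'$ lift identity functors, which
are exact, so they are equivalences by Lemma~\ref{lem-exact}.  Hence $F$ is an equivalence.
Uniqueness follows from Proposition~\ref{prop-natural}, and the last statement follows from
Lemma~\ref{lem-exact}.
\end{proof}

Theorem~\ref{thm-rings} now follows from Propositions~\ref{prop-strange} and~\ref{prop-MU}.
We also obtain rigidity in its usual form.

\begin{corollary}\label{cor-MU}
Let $R$ be $MU$ or $BP$.  Suppose $\cD$ is a presentable stable $\infty$-category, and $h\cD$
is equivalent to the homotopy category of $R$-modules.  Then $\cD$ is equivalent to the
$\infty$-category of $R$-modules.
\end{corollary}

\begin{proof}
An object $D$ of $\cD$ is compact if and only if $[D,-]$ preserves coproducts
\cite[Proposition 1.4.4.1]{lurie-ha}.  Also, $\cD$ is compactly generated if and only if every
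nonzero object receives a nonzero map from a compact one.  Both conditions depend only on the
category $h\cD$.  So $\cD$ is the $\Ind$-completion of its compact objects, and these form a
category equivalent to the perfect $R$-modules by Theorem~\ref{thm-rings}.
\end{proof}

\section{Finite spectra}\label{sec-finite}

By Example~\ref{eg-torsion}, the results of the last section apply to $\cF_{t}$ but not to
$\cF$.  In this section we fill the gap by an arithmetic argument.

Recall that $\Ind \cF_{t}$ is the $\infty$-category of rationally trivial spectra.  Let
$\Gamma$ be the fiber of $S\to H\Q$.  It is the colimit of a sequence of torsion finite spectra
$T_{j}$, and for $T\in \cF_{t}$ the map $\Gamma \to S$ induces $T\wedge \Gamma \simeq T$ and
$[T,\Gamma]\cong [T,S]$.  The spectrum $\map(\Gamma,\Gamma)$ is the profinite completion of
$S$.

\begin{lemma}\label{lem-yoneda}
For finite spectra $X$ and $Y$, composition identifies $[X,Y]\otimes \Zhat$ with the group of
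natural transformations $[Y,-]\to [X,-]$ of functors on $h\cF_{t}$.
\end{lemma}

\begin{proof}
For $T\in \cF_{t}$, the groups $[Y,T]_{*}$ are finite, so $[Y,T]$ is the colimit of the groups
$[Y/n!,T]$.  By the Yoneda lemma, the group of natural transformations is $\lim_{n}[X,Y/n!]$.
This is $[X,Y]\otimes \Zhat$, because the groups $[X,Y]_{*}$ are finitely generated.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-sphere}]
We begin with part~(a).  Replacing $\cD$ by the full subcategory on the essential image of
$\Phi$, which is stable, we may assume that $\Phi$ is an equivalence.  Put $D=\Phi S$, and let
$G\colon \cF \to \cD$ be the exact functor $X\mapsto X\wedge D$.

We first compare $\Phi$ and $G$ on torsion spectra.  The functor $\Phi$ restricts to an exact
equivalence from $h\cF_{t}$ to the torsion objects of $h\cD$.  By Theorem~\ref{thm-deep}, this
restriction is induced by a fully faithful exact functor $F\colon \cF_{t}\to \cD$.  Extend $F$
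to $\Ind$-objects, and put $E=F\Gamma$.  Then $FT\simeq T\wedge E$, naturally in $T\in
\cF_{t}$.  The maps $FT_{j}\cong \Phi T_{j}\to D$ are compatible up to homotopy, so they extend
to a map $e\colon E\to D$.  For $T\in \cF_{t}$, the map that $e$ induces on $[FT,-]$ is the
bijection
\[
[FT,E]\cong [T,\Gamma]\cong [T,S]\cong [\Phi T,D].
\]
So the cofiber of $e$ receives no nonzero maps from torsion objects of $\cD$.  In particular it
receives none from $D'/N$, for any $D'\in \cD$ and any $N\geq 1$.  Thus every $N\geq 1$ acts
invertibly on the cofiber, and $T\wedge e$ is an equivalence for all $T\in \cF_{t}$.  This shows
that $F\simeq G|_{\cF_{t}}$.

Next we show that $G$ is an equivalence.  It is fully faithful on $\cF_{t}$, so the unit map
$S\to \map(D,D)$ becomes an equivalence after smashing with $\map(S/p,S/p)$, for every prime $p$.
It is therefore a mod $p$ equivalence for every $p$.  Both sides have finitely generated homotopy
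groups, so the unit map is an equivalence, and $G$ is fully faithful.  Every finite spectrum is
built from $S$ by finitely many shifts and cofibers, and $\Phi$ is exact, so $G$ is also
essentially surjective.

Replacing $\Phi$ by $G^{-1}\Phi$, we may now assume that $\cD=\cF$, that $\Phi S=S$, and that
there is an isomorphism $\theta \colon \id \to \Phi$ of exact functors on $h\cF_{t}$.  We must
extend $\theta$, after a normalization, to $h\cF$.  For $X\in \cF$ and $T\in \cF_{t}$ we have
natural bijections $[\Phi X,T]\cong [\Phi X,\Phi T]\cong [X,T]$.  By Lemma~\ref{lem-yoneda},
there is a unique element $\widehat{\theta}_{X}\in [X,\Phi X]\otimes \Zhat$ such that
\[
\Phi(t)\circ \widehat{\theta}_{X}=\theta_{T}\circ t
\qquad \text{for all $t\colon X\to T$ with $T\in \cF_{t}$,}
\]
and this element is invertible.  The same lemma shows that $\widehat{\theta}$ is natural in $X$
and compatible with suspension, since $\theta$ is.  In particular $\widehat{\theta}_{S}$ is a
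unit of $\Zhat$.  The ring $\Zhat$ acts naturally on $h\cF_{t}$, so after rescaling $\theta$ we
may assume that $\widehat{\theta}_{S}=1$.  Then $\widehat{\theta}_{B}$ lies in $[B,\Phi B]$
whenever $B$ is a finite wedge of spheres.

For general $X$, choose a rational equivalence $b\colon B\to X$ from such a wedge.  Then
$\widehat{\theta}_{X}\circ b=\Phi(b)\circ \widehat{\theta}_{B}$ lies in $[B,\Phi X]$.  Since
$\Zhat/\Z$ is a rational vector space, the map
\[
b^{*}\colon [X,\Phi X]\otimes \Zhat/\Z \longrightarrow [B,\Phi X]\otimes \Zhat/\Z
\]
is an isomorphism.  So $\widehat{\theta}_{X}$ has zero image in the left side, which means that it
lies in the subgroup $[X,\Phi X]$ of $[X,\Phi X]\otimes \Zhat$.  It induces an isomorphism on mod
$p$ homology for every $p$, so it is an equivalence.  Hence $\widehat{\theta}$ is an isomorphism
$\id \to \Phi$ of exact functors on $h\cF$.  This proves (a).

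For part~(b), we know from (a) that $\Phi \cong (-)\wedge \Phi S$.  Since $\Phi$ is essentially
surjective, $\Phi S$ is invertible under the smash product, and so is a sphere.

For part~(c), let $g\colon \Sigma^{n}\to \id$ be a natural transformation on $h\cF$.  By
Proposition~\ref{prop-natural}, its restriction to $h\cF_{t}$ comes from a natural transformation
on $\cF_{t}$, which extends to $\Ind \cF_{t}$.  Let
\[
\alpha \in [\Sigma^{n}\Gamma,\Gamma]\cong \pi_{n}S\otimes \Zhat
\]
be its value on $\Gamma$.  A natural transformation of exact functors between stable
$\infty$-categories commutes with smashing with finite spectra.  Since $T\simeq T\wedge \Gamma$,
it follows that $g_{T}$ is multiplication by $\alpha$ for every $T\in \cF_{t}$.  By naturality and
Lemma~\ref{lem-yoneda}, $g_{X}$ is multiplication by $\alpha$ in $[\Sigma^{n}X,X]\otimes \Zhat$,
for every finite $X$.  Taking $X=S$, we see that $\alpha=g_{S}$ lies in $\pi_{n}S$.  Since
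$[\Sigma^{n}X,X]$ embeds in its completion, $g$ is multiplication by $g_{S}$.
\end{proof}

Part~(c) is related to Freyd's generating hypothesis.  A natural transformation which commutes
with suspension and vanishes on $S$ induces zero on the homotopy groups of every finite spectrum.
The generating hypothesis would force it to be zero, and we have shown this unconditionally.

\section{Infinite spectra}\label{sec-infinite}

We close with what our results say about the homotopy category of all spectra.  Recall that a map
is \emph{phantom} if it vanishes on every finite spectrum mapping to its source.

\begin{corollary}\label{cor-infinite}
Let $\Phi$ be an exact self-equivalence of the homotopy category of spectra.  Then there is an
integer $n$ and there are equivalences $\Sigma^{n}X\to \Phi X$, for all spectra $X$, which are
natural modulo phantom maps.  They are natural on the full subcategory of spectra with finite
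homotopy groups.
\end{corollary}

\begin{proof}
The functor $\Phi$ preserves compact objects, so by Theorem~\ref{thm-sphere}(b) it agrees with
some $\Sigma^{n}$ on $h\cF$.  We may assume $n=0$.  For $W\in \cF$ we then have $[W,X]\cong [\Phi
W,\Phi X]\cong [W,\Phi X]$, naturally in $W$ and $X$.  By the representability theorem of Brown and
Adams, every natural transformation $[-,X]\to [-,Y]$ on $h\cF$ is induced by a map $X\to Y$, unique
modulo phantom maps; see~\cite{christensen-strickland}.  This gives the required equivalences.  A
spectrum with finite homotopy groups is a Brown-Comenetz dual (formed with $\Q/\Z$), so it receives
no nonzero phantom maps.
\end{proof}

Our method does not remove the phantom maps from this statement.  A map $P\to \HFp$ always extends
over cells of high dimension, so Eilenberg-Mac\,Lane spectra cannot serve as the targets $T$ in
Definition~\ref{defn-deep}.

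\begin{question}
Suppose an exact self-equivalence of the homotopy category of all spectra is the identity on finite
spectra.  Must it be isomorphic to the identity?
\end{question}

Margolis's uniqueness conjecture~\cite{margolis-book}, in which no model is assumed to exist, is
also known modulo phantom maps~\cite{christensen-strickland}, and we expect the two problems to be
related.

Finally, the only role of strangeness in this paper is to make a category deep.  We do not know how
close it comes to being necessary.

\begin{question}
Let $R$ be a connective ring spectrum of finite type such that $\bousclass{IR}=\bousclass{\HFp}$,
for instance $ko$ at the prime $2$.  When does the conclusion of Theorem~\ref{thm-rings} hold for
the $p$-torsion perfect $R$-modules?
\end{question}

\end{document}
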